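\documentclass[11pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\Omega}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\Lb}{\overline{L}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\title[Exact Sobolev Range on Worm Domains]{The exact $L^p$-Sobolev range of the\\ Bergman projection on Worm Domains in $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Bergman projection of the smooth bounded worm domain of Barrett and \c{S}ahuto\u{g}lu in $\C^n$, $n\geq2$, with total winding $\omega$, is bounded on the Sobolev space $W^{p,s}$, where $1<p<\infty$ and $s\geq0$, if and only if $|s-n(1/p-1/2)|<\pi/\omega$.
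\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Write $P$ for the Bergman projection of a bounded domain $\D\subset\C^n$. It sends a function in $L^2(\D)$ to the nearest element of the subspace $A^2(\D)$ of holomorphic functions.

If $\D$ is smooth and strongly pseudoconvex, then $P$ preserves the Sobolev space $W^{p,s}(\D)$ of order $s$ and exponent $p$ for all $s\geq0$ and $1<p<\infty$ \cite{PS,Lig}. For $p=2$ the same is true on many weakly pseudoconvex domains; see \cite{Str}.

The worm domains of Diederich and Forn\ae{}ss \cite{DF} in $\C^2$ show that pseudoconvexity alone is not enough. Let $\nu$ be $\pi$ divided by the total winding. Following work of Kiselman \cite{Kis}, Barrett \cite{Bar} proved that $P$ is unbounded on $W^{2,s}$ for $s\geq\nu$, and Christ \cite{Chr96} went on to prove that $P$ does not preserve $C^\infty(\overline\D)$. Krantz and Peloso \cite{KP} studied $L^p$ bounds on nonsmooth unbounded models and carried their negative results over to the smooth worm. Barrett and \c{S}ahuto\u{g}lu \cite{BS} introduced worm domains in $\C^n$, $n\geq3$, on which $P$ is unbounded on $W^{p,s}$ for $1\leq p<\infty$ and $s\geq\nu+n(1/p-1/2)$. Later irregularity theorems concern unbounded worms with infinite winding \cite{KPS,KMPS} and new worms in $\C^3$ \cite{KPS25}.

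The positive results on the smooth worm stop well short of these thresholds. Boas and Straube \cite{BoS} proved boundedness on $W^{2,k}$ when $k\leq\nu/2$ and $k$ is a positive integer or $1/2$. Berndtsson and Charpentier \cite{BC} proved boundedness on $W^{2,s}$ for $s$ less than half the Diederich--Forn\ae{}ss index. With Liu's computation of the index \cite{Liu}, this again gives a range below $\nu/2$. To our knowledge, it has remained open whether Barrett's threshold is sharp, and boundedness on $L^p$ of a smooth bounded worm has not been proved for any $p\neq2$.

In this paper we find the exact range for all $1<p<\infty$. The threshold of \cite{BS} turns out to be sharp, there is a second region of irregularity at \emph{low} orders when $p<2$, and $P$ is bounded everywhere in between.

We work on the domains of \cite{BS}, allowing also $n=2$. For $\alpha>0$ and $\beta>1$ let
\[
\D_{\alpha\beta}=\left\{(z_1,z',z_n):\big|z_1-e^{2i\alpha\ln|z_n|}\big|^2+|z'|^2+\sigma(|z_n|^2-\beta^2)+\sigma(1-|z_n|^2)<1\right\},
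\]
where $z'\in\C^{n-2}$, $\sigma(t)=Me^{-1/t}$ for $t>0$, $\sigma(t)=0$ for $t\leq0$, and $M\geq e^3$. The total winding is $2\alpha\ln\beta$.

\begin{theorem}\label{Main}
Let $n\geq2$, $1<p<\infty$ and $s\geq0$. The Bergman projection of $\D_{\alpha\beta}$ is bounded on $W^{p,s}(\D_{\alpha\beta})$ if and only if
\[
\left|s-n\left(\frac1p-\frac12\right)\right|<\frac{\pi}{2\alpha\ln\beta}.
\]
\end{theorem}

Spaces of fractional order are defined by complex interpolation, and boundedness means that $\|Pf\|_{W^{p,s}}\leq C\|f\|_{W^{p,s}}$ for $f\in W^{p,s}\cap L^2$. We do not treat $p=1$. The cases $p=2$ and $s=0$ read as follows.

\begin{corollary}\label{CorL2}
$P$ is bounded on $W^{2,s}(\D_{\alpha\beta})$, $s\geq0$, exactly when $s<\frac{\pi}{2\alpha\ln\beta}$.
\end{corollary}

\begin{corollary}
$P$ is bounded on $L^p(\D_{\alpha\beta})$, $1<p<\infty$, exactly when $\left|\frac1p-\frac12\right|<\frac{\pi}{2n\alpha\ln\beta}$.
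\end{corollary}

\begin{remark}
Corollary \ref{CorL2} does not depend on the particular function $\sigma$. It holds for every smooth worm closed off by a convex function of $\ln|z_n|$, and so it settles the question of sharpness for the classical worms in $\C^2$; see Remark \ref{General}.
\end{remark}

We regard $\D_{\alpha\beta}$ as a family of balls over an annulus. On functions that are holomorphic on the balls, the $\dbar$-Neumann problem becomes a scalar second order equation, which we estimate in $L^p$ by comparison with two positive supersolutions. Several ingredients are borrowed. Lifts of vector fields tangent to the boundary, and their commutators, are standard in the study of families of Bergman spaces; see \cite{Wang} and the work of Berndtsson and Schumacher cited there. Berndtsson \cite{Ber} used differential inequalities to obtain estimates for $\dbar$ beyond $L^2$. Our weight $m$ is modeled on the reciprocal of the local radius in \cite{Chr91}. A Dirichlet problem across the annulus already governs Christ's a priori estimates \cite{Chr96}; here $\nu^2$ enters as the lowest Dirichlet eigenvalue of an interval.

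Section \ref{Geometry} describes the fibration, section \ref{Apriori} contains the main estimate, and Theorem \ref{Main} is deduced in section \ref{Proof}.

\section{Geometry of the Fibration}\label{Geometry}

Throughout, $p'$ is the exponent conjugate to $p$, and
\[
\omega=2\alpha\ln\beta,\qquad \nu=\pi/\omega,\qquad \tau=\tau(p,s)=s-n(1/p-1/2).
\]
Note that $\tau(p',-s)=-\tau(p,s)$.

We use the coordinates $z=(z_1,z')\in\C^{n-1}$ and $\zeta=x+iy=2\alpha\log z_n\in\C/4\pi i\alpha\mathbb Z$. The image of $\D_{\alpha\beta}$ is called $\D$, and $dV$ and $\langle\cdot,\cdot\rangle$ refer to Lebesgue measure in $(z,\zeta)$. The unitary map $f\mapsto z_nf/2\alpha$ intertwines the two Bergman projections and preserves all Sobolev spaces, so it suffices to study $\D$. Put
\begin{gather*}
\eta(x)=\sigma(e^{x/\alpha}-\beta^2)+\sigma(1-e^{x/\alpha}),\qquad R^2=1-\eta,\\
\cc(x)=(e^{ix},0,\dots,0),\qquad \xi=z-\cc(x),\qquad w=z_1e^{-ix}.
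\end{gather*}
Then $\D=\{\rho>0\}$, where
\[
\rho=R^2-|\xi|^2=2\re w-|z|^2-\eta .
\]
The \emph{fibers} $\{\zeta=\text{const}\}$ are balls with center $\cc$ and radius $R$.

The function $\eta\geq0$ vanishes exactly on $[0,\omega]$. Where $0<\eta\leq1$ we have $\eta=\sigma(t)$ with $0<t\leq1/3$, and $\alpha^2t^4\eta''/\eta$ equals
\[
(t+\beta^2)\big((1-2t)(t+\beta^2)+t^2\big)\quad\text{if }x>\omega,\qquad (1-t)(1-3t+t^2)\quad\text{if }x<0 .
\]
Hence, on the compact interval $\{\eta\leq1\}$, we have $\eta''\geq0$, $(\eta')^2\lesssim\eta$, and
\begin{equation}\label{Caps}
\eta+\eta''\approx\lambda_+(x-\omega)+\lambda_-(-x).
\end{equation}
Here $\lambda_\pm\in C^\infty(\R)$ are chosen to vanish for $t\leq0$, to have positive derivative for $t>0$, and to equal $t^{-4}e^{-\alpha/(\beta^2t)}$ and $t^{-4}e^{-\alpha/t}$, respectively, for small $t>0$.

The local defining function
\begin{equation}\label{Psh}
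-e^y\rho=|ze^{-i\zeta/2}|^2-2\re(z_1e^{-i\zeta})+\eta e^y
\end{equation}
is plurisubharmonic, and strictly so where $\eta+\eta''>0$. Thus $\D$ is a smooth pseudoconvex domain, strongly pseudoconvex over $x\notin[0,\omega]$. For small $\eps>0$ the domain $\D^\eps=\{\rho>\eps\}$ is smooth and strongly pseudoconvex, since it is obtained by replacing $\eta$ with $\eta+\eps$. When we work on $\D^\eps$, this replacement is understood in $\rho$, in $R$, and in everything defined below; $\eps$ is then added to the right side of \eqref{Caps}.

Call an open interval $I$ \emph{admissible} if $[0,\omega]\subset I\Subset\{\eta<1\}$, and put $\D_I=\D\cap\{x\in I\}$. All estimates on $\D^\eps_I$ will be uniform for small $\eps\geq0$.

With $a\cdot b=\sum a_jb_j$, define
\begin{gather*}
\ell_0=-\eta'/R^2,\qquad \ell_1=\xi\cdot\overline{\cc'}/R^2,\qquad \ell=\ell_0+\ell_1,\qquad \gamma=(n\ell-\ell_0)/2,\\
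a=\cc'+\ell\xi,\qquad L=\partial_x-i\partial_y+a\cdot\partial_z=X-iY,
\end{gather*}
where $X$ and $Y$ are real vector fields. The functions $\ell,\gamma,a$ are holomorphic in $z$ and independent of $y$. A subscript $x$ denotes the derivative with $z$ fixed. We also set
\begin{gather*}
A=a_x\cdot\partial_z,\qquad Z=\tfrac12(A+\overline A),\qquad d\mu=\rho^{-n}R^2\,dV,\\
\Lambda=R^{-2}|w-\eta-i\eta'|^2+\eta+\eta'',\qquad B=\Lambda/\rho .
\end{gather*}
We will often use that $\sqrt\Lambda=\sqrt{B\rho}\leq B+\rho$.

\begin{proposition}\label{Fields}
Let $I$ be admissible. The following hold on $\D_I^\eps$.
\begin{itemize}
\item[i.] $L\rho=\ell\rho$ and $\dv L=2\gamma$. The fields $X$ and $Y$ are divergence free for $\mu$.
\item[ii.] $[\Lb,L]=A-\overline A$ and $A\rho=\Lambda+\ell_x\rho$.
\item[iii.] $\Lambda\approx|z_1|^2+\eta+\eta''$. Each of $\ell-i$, $\ell_x$, $\gamma_x$, $a_x$, $a_1$ is $O(\sqrt\Lambda)$, and $Z\log\rho$ and $\dv_\mu Z$ are $O(B+\rho)$.
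\end{itemize}
\end{proposition}

\begin{proof}
We have $\rho_x=\ell R^2+\cc'\cdot\overline\xi$ and $a\cdot\partial_z\rho=-\cc'\cdot\overline\xi-\ell|\xi|^2$, so $L\rho=\ell\rho$. Also $\dv L=(n-1)\ell+\ell_1=2\gamma=-L\log(\rho^{-n}R^2)$. This proves i.

The formula for the commutator follows from $\Lb a=a_x$. Put $E=w-\eta-i\eta'$. From $R^2\ell=i-iw-\eta'$ and $\cc'=i\cc$ we get
\begin{gather*}
R^2(1+i\ell)=E,\qquad R^2\ell_x=-w-\eta''+\eta'\ell,\\
a_x=-(1+i\ell)\cc+\ell_x\xi,\qquad a_1=(i-\ell)e^{ix}+\ell z_1 .
\end{gather*}
Therefore $A\rho=(1+i\ell)(\overline w-1)-R^2\ell_x+\ell_x\rho$. Since $\overline w-1=\overline E-R^2-i\eta'$, the first term equals $R^{-2}|E|^2-w+\eta+\eta'\ell$, and ii follows.

The comparison in iii follows from $(\eta')^2\lesssim\eta$ and $\eta''\geq0$. The other bounds follow from the displayed formulas, ii, and $\dv A=2\gamma_x$.
\end{proof}

For real functions write $\nabla_0f=(Xf,Yf)$ and $\Delta_0f=(X^2+Y^2)f=\re\Lb Lf$. Then
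\begin{equation}\label{LogRho}
\nabla_0x=(1,0),\qquad \nabla_0\log\rho=(\re\ell,-\im\ell),\qquad \Delta_0\log\rho=\re\ell_x .
\end{equation}

\section{A Priori Estimates}\label{Apriori}

Call a function \emph{fiberwise holomorphic} if it is holomorphic in $z$. The orthogonal projection $\Pi$ onto such functions acts on each fiber as the Bergman projection of that ball. The operators
\[
D=\partial_x+i\partial_y,\qquad D^*=-(L+2\gamma)
\]
preserve fiberwise holomorphic functions. On these functions $D=\Lb$, and so $D^*$ is the formal adjoint of $D$ by Proposition \ref{Fields}.i.

Let $\cR=\xi\cdot\partial_z$ and $\cR_k=\prod_{j=0}^{k-1}(\cR+n+j)$. On each fiber, $\cR_k$ is a constant multiple of the operator $R^{0,k}$ of \cite{Zhu}. For $s\in\R$, an integer $k\geq\max(s,0)$, and fiberwise holomorphic $g$, put
\[
\|g\|_{p,s,I}=\|\rho^{k-s}\cR_kg\|_{L^p(\D_I)} .
\]
Let $\mathcal C_I$ be the set of functions in $C^\infty(\overline\D)$ supported over a compact subset of $I$.

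On a smooth bounded domain with boundary distance $d$, holomorphic functions satisfy
\begin{equation}\label{HolSob}
\|h\|_{W^{p,s}}\approx\sum_{|J|\leq k}\|d^{\,k-s}\partial^Jh\|_{L^p},\qquad 0\leq s\leq k;
\end{equation}
see \cite{Lig} and \cite[Section 4]{JK}. We also need the following standard facts about the ball (see \cite[Chapter 2]{Zhu}, \cite{ZZ} and \cite{Lig}), which we state after integration in $\zeta$. Here $I$ is admissible and $g,h$ are fiberwise holomorphic.
\begin{itemize}
\item[(B1)] Different choices of $k$ give equivalent norms, and $\|g\|_{p,s,I}\approx\sum_{|J|\leq k}\|\rho^{k-s}\partial_z^Jg\|_{L^p(\D_I)}$. The same holds on each fiber separately.
\item[(B2)] For square integrable $g,h$ we have $|\langle g,h\rangle_{\D_I}|\lesssim\|g\|_{p,s,I}\|h\|_{p',-s,I}$. Conversely, $\|g\|_{p,s,I}\lesssim\sup|\langle g,h\rangle|$, the supremum being over fiberwise holomorphic $h\in\mathcal C_I$ with $\|h\|_{p',-s,I}\leq1$.
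\item[(B3)] $\|\Pi f\|_{p,s,I}\lesssim\|f\|_{W^{p,s}(\D)}$ for $s\geq0$, and $\|\Pi f\|_{C^j(\overline{\D_I})}\lesssim\|f\|_{C^{j+1}(\overline\D)}$.
\item[(B4)] The complex tangential field $\mathcal T=\overline{\ell_1}\cR-\cc'\cdot\partial_z$ satisfies $\|\rho^{t+1/2}\mathcal Tg\|_{L^p}\lesssim\|\rho^tg\|_{L^p}$ on each fiber, for $t\geq0$. (Indeed, $\rho^{1/2}|\mathcal Tg|$ is dominated by the invariant gradient of $g$.)
\end{itemize}

\begin{proposition}\label{Estimate}
Let $1<p<\infty$, $s\in\R$ and $|\tau|<\nu$, and let $I\Subset I'$ be admissible. There is an integer $k$ for which the following holds. Suppose that $u,g,h$ are fiberwise holomorphic and smooth on the closure of $\D^\eps_{I'}$, and that
\[
Dh=0,\qquad D^*u=g-h .
\]
Then for every $N_0\geq0$,
\[
\|h\|_{p,s,I}\lesssim\big\|\rho^{N_0}(|u|+|h|)\big\|_{L^p(\D^\eps_{I'})}+
\begin{cases}\|g\|_{p,s,I'}&\text{if }p\geq2,\\ \|g\|_{C^{k+1}}&\text{if }p<2,\end{cases}
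\]
with a constant independent of $\eps,u,g,h$.
\end{proposition}

The proof is given after two lemmas. The first one constructs the supersolutions, and it is the only place in this section where $|\tau|<\nu$ is used.

\begin{lemma}\label{Weight}
There are a smooth function $m\geq1$ on $\D^\eps_{I'}$ and a positive $\varphi\in C^\infty(\R)$ such that
\begin{equation}\label{mBounds}
B\lesssim m^2\lesssim\rho^{-1},\qquad |\nabla_0m|\lesssim m^2,\qquad |Zm|\lesssim(B+\rho)m,
\end{equation}
and such that $\phi_1=\rho^{\tau}\varphi(x)m^{-1/p'}$ and $\phi_2=\rho^{-\tau}\varphi(x)m^{-1/p}$ satisfy
\begin{equation}\label{Super}
-\Delta_0\phi_j/\phi_j\geq cm^2-C(B+\rho),\qquad j=1,2 .
\end{equation}
The function $\varphi$ and the constants $c,C>0$ are independent of $\eps$.
\end{lemma}

\begin{proof}
Fix $\nu_1$ with $|\tau|<\nu_1<\nu$. Since $\nu_1\omega<\pi$, there is a positive $\varphi$ equal to $\cos(\nu_1(x-\omega/2))$ on a neighborhood of $[0,\omega]$. Outside that neighborhood $\Lambda\gtrsim1$. By \eqref{LogRho} and Proposition \ref{Fields}.iii, the functions $\Phi=\rho^{\pm\tau}\varphi$ satisfy
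\begin{equation}\label{Flat}
-\frac{\Delta_0\Phi}{\Phi}=-\frac{\varphi''}{\varphi}-\tau^2|\ell|^2\mp\tau\re\Big(\ell_x+2\ell\frac{\varphi'}{\varphi}\Big)\geq\nu_1^2-\tau^2-C(B+\rho),
\end{equation}
and $2|\nabla_0\log\Phi|\leq C_0$ for some $C_0$. For $\theta\in\{1/p,1/p'\}$ and $f>0$ put
\[
\mathcal Q(f)=\Delta_0f-(1+\theta)|\nabla_0f|^2/f-C_0|\nabla_0f| .
\]
Differentiation gives
\begin{equation}\label{Product}
-\frac{\Delta_0(\Phi m^{-\theta})}{\Phi m^{-\theta}}\geq-\frac{\Delta_0\Phi}{\Phi}+\frac{\theta\,\mathcal Q(m)}{m},
\end{equation}
and the Cauchy--Schwarz inequality gives $\mathcal Q(f_1+f_2)\geq\mathcal Q(f_1)+\mathcal Q(f_2)$. We will take $m=T+m_0+m_++m_-$, where $T$ is a large constant.

\emph{The term $m_0$.} Let $b=(|z_1|^2+\eps)/\rho\lesssim B$ and $m_0=(1+b)^{1/2}$. We have $L|z_1|^2=a_1\overline z_1$ and $\Lb L|z_1|^2=(a_1)_x\overline z_1+|a_1|^2$. Proposition \ref{Fields} therefore gives $|\nabla_0b|\lesssim\sqrt{bB}$, $|\Delta_0b|\lesssim B$ and $|Zb|\lesssim(1+b)(B+\rho)$. Hence
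\begin{equation}\label{m0}
|\nabla_0m_0|\lesssim B,\qquad |Zm_0|\lesssim(B+\rho)m_0,\qquad \mathcal Q(m_0)\geq-CB .
\end{equation}

\emph{The terms $m_\pm$.} Write $t=x-\omega$ and $\lambda=\lambda_+$. The equation
\[
r^2\lambda(t+r)=\rho
\]
has a unique solution $r>\max(0,-t)$, and $r$ is smooth and bounded. Put $m_+=1/r$. Then $\lambda(t)/\rho\leq m_+^2\lesssim1/\rho$. The function $\psi=\lambda/\lambda'$ is smooth and positive on $(0,\infty)$, and $\psi$ and $\psi'$ tend to $0$ at $0$. Evaluate $\psi$ at $t_1=t+r$ and set $\vartheta=2\psi/(r+2\psi)\in(0,1)$. Implicit differentiation yields
\[
dr=-(1-\vartheta)\,dt+\tfrac12\vartheta r\,d\log\rho,\qquad
d\vartheta=\frac{2\big(r\psi'\,(dt+dr)-\psi\,dr\big)}{(r+2\psi)^2}.
\]
Using \eqref{LogRho}, we obtain in turn
\[
|\nabla_0r|=1+O(\vartheta),\qquad |\nabla_0(t+r)|\lesssim\vartheta,\qquad |\nabla_0\vartheta|\lesssim\vartheta/r,\qquad |\Delta_0r|\lesssim\vartheta/r .
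\]
Thus $|\nabla_0m_+|=(1+O(\vartheta))m_+^2$ and $\Delta_0m_+=(2+O(\vartheta))m_+^3$, so that
\[
\mathcal Q(m_+)\geq(1-\theta-C\vartheta)m_+^3-Cm_+^2 .
\]
Since $Zt=0$, we also have $|Zm_+|\lesssim(B+\rho)m_+$.

We claim that for each $\delta>0$ we have $m_+^2\leq C_\delta(1+B)$ on the set $\{\vartheta\geq\delta\}$. On this set $r\leq2\psi(t_1)/\delta$. Choose $t_\delta>0$ so that $|\psi'|\leq\delta/4$ on $(0,t_\delta]$. If $t_1\leq t_\delta$, then $r\leq t_1/2$ and $\psi\geq\psi(t_1)/2$ on $[t,t_1]$. Consequently
\[
\log\frac{\lambda(t_1)}{\lambda(t)}=\int_t^{t_1}\frac1\psi\leq\frac4\delta,
\]
and $m_+^2=\lambda(t_1)/\rho\leq e^{4/\delta}\lambda(t)/\rho\leq C_\delta B$ by \eqref{Caps}. If $t_1>t_\delta$, then either $r\geq t_\delta/2$, in which case $m_+\leq C_\delta$, or $t\geq t_\delta/2$, in which case $m_+^2\lesssim1/\rho\leq C_\delta B$. This proves the claim. In each case we found $m_+\leq C_\delta$ or $m_+^2\leq C_\delta B$, so $\vartheta m_+^3\leq\delta m_+^3+C_\delta(1+Bm_+)$ everywhere. Since $\theta<1$, a small choice of $\delta$ gives
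\begin{equation}\label{mplus}
\mathcal Q(m_+)\geq cm_+^3-C(1+Bm_+).
\end{equation}
Define $m_-$ in the same way, with $t=-x$ and $\lambda=\lambda_-$.

The bounds \eqref{mBounds} now follow from the above, \eqref{Caps} and Proposition \ref{Fields}.iii. By \eqref{Flat}--\eqref{mplus},
\[
-\frac{\Delta_0\phi_j}{\phi_j}\geq\nu_1^2-\tau^2-\frac CT+c\,\frac{m_+^3+m_-^3}{m}-C(B+\rho),
\]
with constants independent of $T$. Fix $T\geq1$ so that $C/T\leq(\nu_1^2-\tau^2)/2$. Considering separately the cases $m_++m_-\geq m/2$ and $T+m_0\geq m/2$, we see that $m^2\lesssim1+B+(m_+^3+m_-^3)/m$. This gives \eqref{Super}.
\end{proof}

Next we introduce the operators
\[
\nabla_L=L+\gamma=\nabla_X-i\nabla_Y,\qquad \nabla_{\Lb}=\Lb-\overline\gamma=\nabla_X+i\nabla_Y,
\]
where $\nabla_X=X+i\im\gamma$ and $\nabla_Y=Y+i\re\gamma$. The last two are skew-symmetric for $\mu$. With $\nabla f=(\nabla_Xf,\nabla_Yf)$ we have $\re(\overline f\nabla f)=|f|\nabla_0|f|$, and so $\big|\nabla_0|f|\big|\leq|\nabla f|$.

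Fix $\chi\in C^\infty(\overline{I'})$ with $0<\chi\leq1$ on $I'$, $\chi=1$ on $I$, and $\chi=0$ at the endpoints of $I'$. For large integers $k$ and $N$ put
\[
\kappa=k+n/2,\qquad q=\sqrt\rho/\chi(x),\qquad W_0=\chi^{Np}\rho^{-\tau p},\qquad \|f\|_*^p=\int|f|^pW_0 .
\]
For the rest of this section, integrals are over $\D_{I'}^\eps$ with respect to $\mu$. We will use the weights
\[
W_1=\chi^{Np}\phi_2\phi_1^{1-p}=W_0\,m^{p-2}\varphi^{2-p},\qquad W_2=W_0\,m^{-2}.
\]
For $x\notin I$ we have $m^2\gtrsim B\gtrsim1/\rho$, and hence $1/\chi\lesssim qm$. Therefore
\begin{equation}\label{WBounds}
|\nabla_0W_j|\leq C_N(1+q)mW_j,\qquad |ZW_j|\leq C(B+\rho)W_j,\qquad j=0,1,2 .
\end{equation}
Here $C$ does not depend on $N$, because $Z\chi=0$.

\begin{lemma}\label{Energy}
Let $W$ be $W_1$ or $W_2$, and let $k$ be sufficiently large. There is a real function $Q_W$ satisfying
\[
(\kappa/2-C)B-C_k\rho\leq Q_W\leq C_km^2,
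\]
with $C$ independent of $k$ and $N$, that has the following property. If $\rho^{-\kappa}f$ is fiberwise holomorphic and smooth on the closure of $\D^\eps_{I'}$, then
\begin{align}
-\re\int W|f|^{p-2}\overline f\,\nabla_{\Lb}\nabla_Lf&\geq\mathcal G_W(f)+\int Q_WW|f|^p,\label{Plus}\\
-\re\int W|f|^{p-2}\overline f\,\nabla_L\nabla_{\Lb}f&\geq\mathcal G_W(f)-\int Q_WW|f|^p,\label{Minus}
\end{align}
where
\[
\mathcal G_W(f)=\int W|f|^{p-2}\Big(|\nabla f|^2+(p-2)\big|\nabla_0|f|\big|^2\Big)+\int|f|^{p-1}\nabla_0|f|\cdot\nabla_0W .
\]
The integrands are taken to be zero where $f=0$.
\end{lemma}

\begin{proof}
By Proposition \ref{Fields}.ii, the operators $\nabla_{\Lb}\nabla_L$ and $\nabla_L\nabla_{\Lb}$ equal $\nabla_X^2+\nabla_Y^2\pm\mathcal S$, respectively, where
\[
\mathcal S=\tfrac12[\nabla_{\Lb},\nabla_L]=Z-\overline A+\re\gamma_x .
\]
Since $\overline A$ annihilates $\rho^{-\kappa}f$, we have $\overline Af=\kappa(B+\overline{\ell_x})f$. Integrating the term containing $Z$ by parts gives $-\re\int W|f|^{p-2}\overline f\mathcal Sf=\int Q_WW|f|^p$, with
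\[
Q_W=\kappa B+\re(\kappa\ell_x-\gamma_x)+\tfrac1p(Z\log W+\dv_\mu Z).
\]
The middle term is at most $C\kappa\sqrt{B\rho}\leq\kappa B/2+C_k\rho$ in absolute value. The last term is $O(B+\rho)$, uniformly in $k$ and $N$. This proves the bounds on $Q_W$.

Integrating $\nabla_X^2+\nabla_Y^2$ by parts produces $\mathcal G_W(f)$. When $p<2$ we first replace $|f|^{p-2}$ by $(|f|^2+\delta)^{(p-2)/2}$. As $\delta\to0$, Fatou's lemma applies to the nonnegative term quadratic in $\nabla f$, and dominated convergence applies to the others. No boundary terms arise: $f$, $\nabla f$ and $\nabla^2f$ are $O(\rho^\kappa)$ because $L\rho=\ell\rho$, the weights grow at most like a fixed power of $1/\rho$, and $W$ vanishes to order $Np$ over the endpoints of $I'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Estimate}]
\emph{Step 1: differentiating the equations.} In the coordinates $(\xi,\zeta)$, and on fiberwise holomorphic functions,
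\[
-D^*=\partial_x-i\partial_y+\ell_0(\cR+n-1)+\ell_1(\cR+n),\qquad D=\partial_x+i\partial_y-\cc'\cdot\partial_\xi .
\]
The function $\ell_1$ is linear in $\xi$, so $\cR\ell_1=\ell_1(\cR+1)$ as operators. Also $\cR\partial_\xi=\partial_\xi(\cR-1)$. It follows that
\[
-\cR_kD^*=(L+2\gamma+k\ell_1)\cR_k,\qquad D\cR_k=\cR_kD-k\,\cc'\cdot\partial_z\cR_{k-1}.
\]
The function $\Gamma=\rho^\kappa R^{-2k-1}$ satisfies $L\log\Gamma=\gamma+k\ell_1$. Hence $v=\Gamma\cR_ku$, $F=\Gamma\cR_kg$ and $H=\Gamma\cR_kh$ satisfy
\begin{equation}\label{System}
\nabla_Lv=H-F,\qquad \nabla_{\Lb}H=G,\qquad\text{where } G=k\Gamma\big(\mathcal T+(n+k-1)\overline{\ell_1}\big)\cR_{k-1}h .
\end{equation}
By the definition of $\tau$,
\begin{equation}\label{Norms}
\|\Gamma f\|_*\approx\|\chi^N\rho^{k-s}f\|_{L^p(dV)} .
\end{equation}
Applying (B4) and then (B1) on each fiber, we get
\begin{equation}\label{GBound}
\|G\|_*\lesssim\|\chi^N\rho^{k-s-1/2}\cR_{k-1}h\|_{L^p(dV)}\lesssim\|\sqrt\rho\,H\|_*\leq\|qH\|_* .
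\end{equation}

\emph{Step 2: a coercive estimate for $v$.} Let $\mathcal J$ be the left side of \eqref{Plus} for $f=v$ and $W=W_1$, and let $\mathcal E=\int W_1|v|^{p-2}|\nabla v|^2$. Put $U=|v|$, $\widetilde\phi_2=\chi^{Np}\phi_2$, $e_1=\nabla_0\log\phi_1$ and $e_2=\nabla_0\log\widetilde\phi_2$. Then $\nabla_0\log W_1=e_2-(p-1)e_1$. As in Picone's inequality, we use
\[
|\nabla v|^2+(p-2)|\nabla_0U|^2\geq(p-1)|\nabla_0U|^2\geq(p-1)\big(2U\nabla_0U\cdot e_1-U^2|e_1|^2\big)
\]
and integrate by parts:
\begin{align*}
\mathcal G_{W_1}(v)&\geq\int W_1\Big(\tfrac1p\nabla_0U^p\cdot\big((p-1)e_1+e_2\big)-(p-1)U^p|e_1|^2\Big)\\
&=-\int W_1U^p\Big(\frac1{p'}\frac{\Delta_0\phi_1}{\phi_1}+\frac1p\frac{\Delta_0\widetilde\phi_2}{\widetilde\phi_2}\Big).
\end{align*}
The quotient $\Delta_0\widetilde\phi_2/\widetilde\phi_2$ differs from $\Delta_0\phi_2/\phi_2$ by at most $C_N(q+q^2)m^2$. Moreover $\rho\leq q^2m^2$. So \eqref{Super} and Lemma \ref{Energy} give
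\[
\mathcal J\geq\int W_1|v|^p\Big(cm^2+(\kappa/2-C)B-C_{k,N}(q+q^2)m^2\Big),
\]
with $C$ independent of $k$ and $N$. We now fix a large $k$ with $\kappa/2\geq C$, and then fix $N\geq3$ with $(N-1)/2\geq N_0+s$. From here on constants may depend on both.

Since $q+q^2\leq\delta+C_\delta q^{Np}$ for each $\delta>0$, we obtain $\|mv\|_*^p\lesssim|\mathcal J|+\|q^Nmv\|_*^p$. Going back to \eqref{Plus} and using \eqref{WBounds}, we also have
\[
\min(1,p-1)\,\mathcal E\leq|\mathcal J|+C\|mv\|_*^p+C\mathcal E^{1/2}\Big(\int(1+q)^2W_0|mv|^p\Big)^{1/2}.
\]
Together these give
\begin{equation}\label{Coercive}
\mathcal E+\|mv\|_*^p\lesssim|\mathcal J|+\|q^Nmv\|_*^p .
\end{equation}

\emph{Step 3: the right-hand side.} By \eqref{System}, $\nabla_{\Lb}\nabla_Lv=G-\nabla_{\Lb}F$. Put $\mathcal F=\|F\|_*$ if $p\geq2$, and $\mathcal F=\|F\|_*+\|\nabla_{\Lb}F\|_*$ if $p<2$. For $p<2$, H\"older's inequality gives $|\mathcal J|\lesssim(\mathcal F+\|G\|_*)\|mv\|_*^{p-1}$. For $p\geq2$ we first integrate the term containing $F$ by parts, and find
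\begin{align*}
|\mathcal J|&\lesssim\int W_1\Big(|F||v|^{p-2}|\nabla v|+\big((1+q)m|F|+|G|\big)|v|^{p-1}\Big)\\
&\lesssim\mathcal F\,\mathcal E^{1/2}\|mv\|_*^{p/2-1}+(\mathcal F+\|G\|_*)\|(1+q)mv\|_*^{p-1}.
\end{align*}
In both cases \eqref{Coercive} and Young's inequality yield
\begin{equation}\label{vBound}
\mathcal E^{1/p}+\|mv\|_*\lesssim\mathcal F+\|G\|_*+\|q^Nmv\|_* .
\end{equation}

\emph{Step 4: recovering $H$.} We claim that
\begin{equation}\label{HBound}
\|H\|_*\lesssim\mathcal F+\|G\|_*+\|q^Nmv\|_*+\|q^NH\|_* .
\end{equation}
If $p\leq2$, then $\|\nabla v\|_*\lesssim\mathcal E^{1/2}\|mv\|_*^{1-p/2}$ by H\"older's inequality. The claim then follows from $H=F+\nabla_Lv$ and \eqref{vBound}.

Let $p>2$. Put $\mathcal E'=\int W_2|H|^{p-2}|\nabla H|^2$ and $S=\|(1+q)H\|_*+\|G\|_*$. Apply \eqref{Minus} to $H$ with the weight $W_2$, and integrate $\nabla_L\nabla_{\Lb}H=\nabla_LG$ by parts. This gives
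\begin{align*}
\mathcal E'&\lesssim\int W_2\big(|G|+(1+q)m|H|\big)|H|^{p-2}|\nabla H|+\int W_0\big((1+q)|G|+|H|\big)|H|^{p-1}\\
&\lesssim(\mathcal E')^{1/2}S^{p/2}+S^p,
\end{align*}
so $\mathcal E'\lesssim S^p$. One more integration by parts gives
\begin{align*}
\|H\|_*^p&=\int W_0|H|^{p-2}\overline H(F+\nabla_Lv)\\
&\lesssim\|F\|_*S^{p-1}+\|mv\|_*\big((\mathcal E')^{1/2}S^{p/2-1}+S^{p-1}\big)\lesssim(\|F\|_*+\|mv\|_*)S^{p-1}.
\end{align*}
As $S\lesssim\|H\|_*+\|q^NH\|_*+\|G\|_*$, Young's inequality and \eqref{vBound} prove \eqref{HBound}.

By \eqref{GBound}, $\|G\|_*\leq\delta\|H\|_*+C_\delta\|q^NH\|_*$, so $\|G\|_*$ can be removed from \eqref{HBound}. Since $\chi^Nq^N=\rho^{N/2}$ and $m\lesssim\rho^{-1/2}$, it follows from \eqref{Norms}, (B1) and the choice of $N$ that
\[
\|q^Nmv\|_*+\|q^NH\|_*\lesssim\|u\|_{p,-N_0,I'}+\|h\|_{p,-N_0,I'}\approx\big\|\rho^{N_0}(|u|+|h|)\big\|_{L^p(\D^\eps_{I'})}.
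\]
Finally, $\|h\|_{p,s,I}\lesssim\|H\|_*$ and $\|F\|_*\lesssim\|g\|_{p,s,I'}\lesssim\|g\|_{C^{k+1}}$, while $\nabla_{\Lb}F=\Gamma(D+k\overline{\ell_1})\cR_kg$ gives $\|\nabla_{\Lb}F\|_*\lesssim\|g\|_{C^{k+1}}$. The proposition follows.
\end{proof}

\begin{remark}\label{General}
Property \eqref{Caps} was used only to construct $m$. When $p=2$ one can take $m=(1+B)^{1/2}$, $\phi_1=\rho^{\tau}\varphi$ and $\phi_2=\rho^{-\tau}\varphi$ instead. Then \eqref{Super} follows from \eqref{Flat}, we have $W_1=W_0$, the weight $W_2$ is not needed, and $m$ is never differentiated. For $p=2$ the next section uses only this case of Proposition \ref{Estimate}. Hence Corollary \ref{CorL2} holds for every smooth convex $\eta\geq0$ with zero set $[0,\omega]$.
\end{remark}

\section{Proof of Theorem \ref{Main}}\label{Proof}

The two directions of the theorem are Lemmas \ref{Sufficient} and \ref{Necessary}. We use the following classical results on smooth bounded pseudoconvex domains in $\C^n$. They apply in our coordinates because the change of variables is smooth up to the boundary.
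\begin{itemize}
\item[(C1)] On a strongly pseudoconvex domain, if $f$ is smooth up to the boundary, then $f-Pf=\dbar^*\varpi$ for a $(0,1)$-form $\varpi\in\operatorname{Dom}\dbar^*$ that is smooth up to the boundary. Moreover $\|\varpi\|_{L^2}\leq C\|f\|_{L^2}$, with $C$ depending only on the diameter \cite{Str}.
\item[(C2)] On a strongly pseudoconvex domain, $P$ is bounded on $W^{p,s}$ for $1<p<\infty$ and $s\geq0$ \cite{PS,Lig}, and its kernel is smooth up to the boundary off the boundary diagonal \cite{Ker}.
\item[(C3)] On a compact subset of the closure containing no weakly pseudoconvex points, each $C^j$ norm of $Pf$ is bounded by some global $C^{j'}$ norm of $f$ \cite{Str}.
\item[(C4)] For each $j$ there is a linear solution operator for $\dbar$ on closed $(0,1)$-forms that is bounded in $W^{2,j}$ \cite{Kohn}.
\item[(C5)] For each $j$ there is a linear differential operator with coefficients smooth up to the boundary that turns a smooth function into one with the same Bergman projection, vanishing to order $j$ on the boundary \cite{Bell}.
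\end{itemize}

We also need a crude interior estimate. Let
\[
|u|_{-j,I}=\sup\big\{|\langle u,\phi\rangle|:\phi\in C_0^\infty(\D^\eps_I),\ \|\phi\|_{C^j}\leq1\big\}.
\]
For admissible $I\Subset I'$ and each $j$ there is $N_0$ such that smooth fiberwise holomorphic functions satisfy
\begin{equation}\label{Interior}
\|\rho^{N_0}u\|_{L^p(\D^\eps_I)}\lesssim\|\rho^jD^*u\|_{L^p(\D^\eps_{I'})}+|u|_{-j,I'},
\end{equation}
and likewise with $D$ in place of $D^*$. Indeed, the systems $(D^*,\dbar_z)$ and $(D,\dbar_z)$ have injective symbols and coefficients that are smooth up to the boundary. The interior $L^p$ estimate on a ball of radius $c\rho$ therefore holds with a constant bounded by a power of $1/\rho$. Multiplying by a higher power of $\rho$ and summing over a Whitney cover gives \eqref{Interior}.

\begin{lemma}\label{Local}
Let $1<p<\infty$, $s\in\R$ and $|\tau|<\nu$, and let $I$ be admissible.
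\begin{itemize}
\item[i.] There is $j$ such that $\|Pf\|_{p,s,I}\lesssim\|f\|_{C^j(\overline\D)}$ for $f\in C^j(\overline\D)$.
\item[ii.] $\|Pf\|_{p,s,I}\lesssim\|\Pi f\|_{p,s,I}$ for $f\in\mathcal C_I$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose admissible intervals $I\Subset I_1\Subset I_2\Subset I_3$, and let $f\in C^\infty(\overline\D)$. Let $P_\eps$ and $\Pi_\eps$ be the projections belonging to $\D^\eps$, $\eps>0$, and put $h_\eps=P_\eps f$ and $g_\eps=\Pi_\eps f$. For a fiberwise holomorphic $\Psi\in C^1(\overline{\D^\eps})$ we have $\dbar\Psi=\frac12D\Psi\,d\overline\zeta$. Hence (C1) gives
\begin{equation}\label{Weak}
\langle f-h_\eps,\Psi\rangle_{\D^\eps}=\langle u_\eps,D\Psi\rangle_{\D^\eps},
\end{equation}
where $u_\eps$ is obtained by applying $\Pi_\eps$ to a fixed smooth multiple of the last component of $\varpi$. Thus $\|u_\eps\|_{L^2}\lesssim\|f\|_{L^2}$. Over $I_3$, the functions $u_\eps,g_\eps,h_\eps$ are smooth up to the boundary, and $D^*u_\eps=g_\eps-h_\eps$ by \eqref{Weak}. Apply \eqref{Interior} first to $h_\eps$ and then to $u_\eps$. For large $N_0$ this gives
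\begin{equation}\label{Crude}
\big\|\rho^{N_0}(|u_\eps|+|h_\eps|)\big\|_{L^p(\D^\eps_{I_1})}\lesssim\|f\|_{C^1}.
\end{equation}

Extend $h_\eps$ and $u_\eps$ by zero. Along a sequence $\eps\to0$ they converge weakly in $L^2(\D)$, and by ellipticity locally uniformly on $\D_{I_3}$, to limits $h$ and $u$. Here $u$ is fiberwise holomorphic, $h$ is holomorphic, and $f-h\perp A^2(\D)$, so $h=Pf$. Proposition \ref{Estimate}, (B3), \eqref{Crude} and Fatou's lemma prove i for smooth $f$. The general case follows by approximation.

For ii, suppose first that $p\geq2$. Put $g=\Pi f$ and $S=\|g\|_{p,s,I}$. By dominated convergence, $\|g_\eps\|_{p,s,I_1}\to S$. If $N_0$ is increased by at least one, then the contribution of $\{\rho<\delta\}$ to the left side of \eqref{Crude} is $O(\delta)$ uniformly in $\eps$, so that side converges as well. Proposition \ref{Estimate} therefore gives, for all large $N_0$,
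\begin{equation}\label{Limit}
\|h\|_{p,s,I}\lesssim S+\big\|\rho^{N_0}(|u|+|h|)\big\|_{L^p(\D_{I_1})}.
\end{equation}
We must bound the last term by $S$. Part i applies to $(p',-s)$, so for some $j\geq1$ and all $\Psi\in C^j(\overline\D)$, (B2) gives
\begin{equation}\label{Test}
|\langle h,\Psi\rangle|=|\langle g,P\Psi\rangle_{\D_I}|\lesssim S\|\Psi\|_{C^j}.
\end{equation}
In particular $|h|_{-j,I_3}\lesssim S$. By \eqref{Interior} and (B1), $\|\rho^{j_1}(|g|+|h|)\|_{L^p(\D_{I_2})}\lesssim S$ for some $j_1$.

Now let $\phi\in C_0^\infty(\D_{I_2})$. The form $\Pi\phi\,d\overline\zeta$ is $\dbar$-closed and smooth on $\overline\D$. By (C4), (B3) and Sobolev embedding, there is a fiberwise holomorphic $\Psi$ with $D\Psi=\Pi\phi$ and $\|\Psi\|_{C^j}\lesssim\|\phi\|_{C^{j_2}}$, for some $j_2\geq j_1$. The limit of \eqref{Weak}, together with (B2) and \eqref{Test}, gives
\[
|\langle u,\phi\rangle|=|\langle u,D\Psi\rangle|=|\langle g-h,\Psi\rangle|\lesssim S\|\phi\|_{C^{j_2}}.
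\]
So $|u|_{-j_2,I_2}\lesssim S$. Since $D^*u=g-h$, estimate \eqref{Interior} now bounds the last term of \eqref{Limit} by a multiple of $S$ when $N_0$ is large.

If $p<2$, we apply the case just proved to $(p',-s)$. For fiberwise holomorphic $\Psi\in\mathcal C_I$,
\[
|\langle Pf,\Psi\rangle|=|\langle\Pi f,P\Psi\rangle_{\D_I}|\lesssim\|\Pi f\|_{p,s,I}\|\Psi\|_{p',-s,I},
\]
and ii follows from (B2).
\end{proof}

\begin{lemma}\label{Sufficient}
If $1<p<\infty$, $s\geq0$ and $|\tau|<\nu$, then $P$ is bounded on $W^{p,s}(\D)$.
\end{lemma}

\begin{proof}
Fix admissible intervals $I\Subset I_1$ and an integer $k>s$, and put $U=\D\setminus\D_I$. For holomorphic $h$ and $E\subset\D$ let $[h]_E=\sum_{|J|\leq k}\|\rho^{k-s}\partial^Jh\|_{L^p(E)}$, with derivatives in all variables. By \eqref{HolSob}, $\|h\|_{W^{p,s}}\approx[h]_{\D_I}+[h]_U$. Cauchy estimates on balls of radius $c\rho$ give $\|\partial_\zeta^jh\|_{p,s-j,I}\lesssim\|h\|_{p,s,I_1}$. Using (B1) with $k-j$ in place of $k$, we conclude that
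\begin{equation}\label{AllDerivs}
[h]_{\D_I}\lesssim\|h\|_{p,s,I_1}.
\end{equation}
Combining this with Lemma \ref{Local}.i and (C3), we find $j\geq k$ such that
\begin{equation}\label{SmoothData}
\|P\Psi\|_{W^{p,s}}+\|P\Psi\|_{p',-s,I_1}\lesssim\|\Psi\|_{C^j(\overline\D)}.
\end{equation}

Next we compare $\D$ with a strongly pseudoconvex domain. Take $\eta_0\in C_0^\infty(I)$, nonnegative and equal to $1$ near $[0,\omega]$, and add a small positive multiple of $\eta_0$ to $\eta$. By \eqref{Psh}, the resulting domain $\D'\subset\D$ is strongly pseudoconvex. Let $P'$ be its Bergman projection, and let $K_t$ and $K'_t$ be the Bergman kernels of $\D$ and $\D'$ with second variable $t\in U$. Choose a smooth $\psi(x)$ that vanishes near $\operatorname{supp}\eta_0$ and equals $1$ near $\R\setminus I$. For $h\in A^2(\D)$,
\[
h(t)=\langle h,\psi K_t'\rangle_\D+\langle h,(1-\psi)K'_t\rangle_{\D'} .
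\]
By (C2), $(1-\psi)K'_t$ and $K'_t\,\dbar\psi$ are smooth on $\overline{\D'}\times\overline U$. Apply (C5) on $\D'$ to the former and extend the result by zero. This gives $b_t\in C^j(\overline\D)$ with $K_t=P(\psi K'_t+b_t)$. Use (C4) to solve $\dbar\Theta_t=K'_t\,\dbar\psi$ with $\Theta_t\in C^j(\overline\D)$. Then $\psi K_t'-\Theta_t\in A^2(\D)$, and with $\Psi_t=b_t+\Theta_t$ we have
\begin{equation}\label{Kernel}
K_t=\psi K'_t+P\Psi_t-\Theta_t .
\end{equation}
All the operations used are linear and continuous, so the derivatives of $\Psi_t$ and $\Theta_t$ in $t$ are bounded in $C^j(\overline\D)$, uniformly for $t\in U$. Note that $\Theta_t$ is fiberwise holomorphic.

By density it suffices to estimate $Pf$ for $f\in C^\infty(\overline\D)$. With a fixed cutoff in $x$, write $f=f_1+f_2$, where $f_1\in\mathcal C_{I_1}$ and $f_2$ is supported in $\overline U$. Integrating \eqref{Kernel} against $f_2(t)$ gives
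\[
Pf_2=\psi P'f_2+P\Psi-\Theta,\qquad \|\Psi\|_{C^j}+\|\Theta\|_{C^j}\lesssim\|f_2\|_{L^1}.
\]
Hence $\|Pf_2\|_{W^{p,s}}\lesssim\|f\|_{W^{p,s}}$ by (C2) and \eqref{SmoothData}.

By \eqref{AllDerivs}, Lemma \ref{Local}.ii and (B3), we have $[Pf_1]_{\D_I}\lesssim\|f\|_{W^{p,s}}$. For $t\in U$, \eqref{Kernel} gives
\[
Pf_1(t)=P'(\psi f_1)(t)+\langle\Pi f_1,P\Psi_t-\Theta_t\rangle_{\D_{I_1}} .
\]
The first term is controlled by (C2) and \eqref{HolSob} on $\D'$. By (B2), (B3) and \eqref{SmoothData}, each derivative of the second term is bounded on $U$ by a multiple of $\|f\|_{W^{p,s}}$. So $[Pf_1]_U\lesssim\|f\|_{W^{p,s}}$ as well.
\end{proof}

For $\tau\geq\nu$ and $n\geq3$, the next lemma is contained in the theorem of \cite{BS}, which is proved there by scaling to a model domain. We give a direct argument that covers both signs of $\tau$. It uses complex powers of $z_1$, as do \cite{Bar,BS,KPS}.

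\begin{lemma}\label{Necessary}
If $1<p<\infty$, $s\geq0$ and $|\tau|\geq\nu$, then $P$ is not bounded on $W^{p,s}(\D)$.
\end{lemma}

\begin{proof}
Suppose that $P$ is bounded. Since $\tau$ is an affine function of $(1/p,s)$, interpolation with $L^2$ allows us to assume that $|\tau|=\nu$. Fix an integer $k>s$ and put
\[
\{f\}_{p,s}=\sum_{|J|\leq k}\big\||z_1|^{|J|-s}\partial^Jf\big\|_{L^p(\D)},
\]
where now all real derivatives are included. Define $\{f\}_{p',-s}$ likewise. Complex interpolation between $L^p$ and $W^{p,k}$, applied to the family $e^{(\lambda-s)^2}|z_1|^{\lambda-s}f$ on the strip $0\leq\re\lambda\leq k$, shows that $\|f\|_{W^{p,s}}\lesssim\{f\}_{p,s}$.

On $\D$ we have $\rho+|z'|^2+\eta\leq2|z_1|$. The part of a fiber where $|z_1|<t$ thus has volume $O(t^n)$, and $z_1$ is bounded away from $0$ on each fiber with $x\notin[0,\omega]$. So, as $\delta\to0^+$,
\begin{equation}\label{Volume}
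\delta\int_{\text{fiber}}|z_1|^{\delta-n}\,dV(z)\quad\text{is uniformly bounded, and tends to $0$ if $x\notin[0,\omega]$.}
\end{equation}
On the other hand, on the set $\mathcal K=\{0<x<\omega,\ |\arg w|<\pi/4,\ 4|z'|^2<|z_1|<1/4\}$ we have $\rho\approx|z_1|$, and $\int_{\mathcal K}|z_1|^{\delta-n}dV\approx1/\delta$.

Because $\re w>0$, the formula $\log z_1=\log w+ix$ defines a holomorphic logarithm on $\D$ with bounded imaginary part. For small $\delta>0$ let
\[
h=z_1^{\,b}\,e^{\zeta/2\alpha},\qquad b=\nu-\frac n2+\delta+\frac i{2\alpha}.
\]
Then $|h|\approx|z_1|^{\nu-n/2+\delta}$ and $h\in A^2(\D)$. For $0\leq x\leq\omega$ we have $Lz_1=iz_1(2-w)$ and $2\gamma=in(1-w)$, and therefore
\[
D^*h=\big(-2i(\nu+\delta)+i(b+n)w\big)h .
\]
For $\phi\in C_0^\infty(0,\omega)$ define
\[
f=h+D^*(\phi(x)h)=\big(\Phi-2i\delta\phi+i(b+n)\phi w\big)h,\qquad \Phi=1-\phi'-2i\nu\phi .
\]
We claim that $Pf=h$. Let $\chi_0$ be a smooth function that vanishes near $0$ and equals $1$ on $[1,\infty)$. Then $\chi_0(\rho/\eps)\phi h$ has compact support in $\D$, so its image under $D^*$ is orthogonal to $A^2(\D)$. Since $L\rho=\ell\rho$, the functions $L\chi_0(\rho/\eps)$ are uniformly bounded and tend to $0$ pointwise as $\eps\to0$. Hence these images converge in $L^2$ to $D^*(\phi h)$, which proves the claim.

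Let $(p_1,s_1)=(p,s)$ if $\tau=\nu$, and $(p_1,s_1)=(p',-s)$ if $\tau=-\nu$. In either case $\nu-n/2-s_1=-n/p_1$. We have
\[
\sum_{|J|\leq k}|z_1|^{|J|}|\partial^Jf|\leq\big(C|\Phi|+C_\phi(\delta+|z_1|)\big)|z_1|^{\nu-n/2+\delta},
\]
with $C$ independent of $\phi$ and $\delta$. By \eqref{Volume} and dominated convergence,
\begin{equation}\label{Small}
\limsup_{\delta\to0}\ \delta^{1/p_1}\{f\}_{p_1,s_1}\leq C\|\Phi\|_{L^{p_1}(0,\omega)} .
\end{equation}
The function $\phi_0=(1-e^{-2i\nu x})/(2i\nu)$ solves $\phi_0'+2i\nu\phi_0=1$. It vanishes at both $0$ and $\omega$, because $\nu\omega=\pi$. Hence we can choose $\phi\in C_0^\infty(0,\omega)$ with $\phi-\phi_0$ and $\phi'-\phi_0'$ small in $L^{p_1}(0,\omega)$, and this makes the right side of \eqref{Small} as small as we please. To reach a contradiction it is enough to show that $\{f\}_{p_1,s_1}\gtrsim\delta^{-1/p_1}$ for small $\delta$, with a constant independent of $\phi$.

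Suppose that $\tau=\nu$. Since $\im b=1/2\alpha$, we have $|\partial_{z_1}^kh|\approx|z_1|^{-k}|h|$. So \eqref{HolSob} gives
\[
\delta^{-1/p}\lesssim\|\rho^{k-s}\partial_{z_1}^kh\|_{L^p(\mathcal K)}\lesssim\|Pf\|_{W^{p,s}}\lesssim\{f\}_{p,s},
\]
as required.

Suppose that $\tau=-\nu$. The functions $\Psi_\eps=(|z_1|^2+\eps^2)^{-\nu}h$ belong to $L^2$, and by \eqref{Volume} they satisfy $\{\Psi_\eps\}_{p,s}\lesssim\delta^{-1/p}$ uniformly in $\eps$. Fix an admissible $I$. The function $f$ is fiberwise holomorphic and $\|f\|_{p',-s,I}\lesssim\{f\}_{p',-s}$. Off $\D_I$ it equals $h$ and is uniformly bounded. By (B2) and (B3),
\[
\langle\Psi_\eps,h\rangle=\langle P\Psi_\eps,f\rangle\lesssim\|P\Psi_\eps\|_{W^{p,s}}\big(\{f\}_{p',-s}+1\big)\lesssim\delta^{-1/p}\big(\{f\}_{p',-s}+1\big).
\]
As $\eps\to0$ the left side increases to $\int_\D|z_1|^{-2\nu}|h|^2dV\gtrsim1/\delta$. Thus $\{f\}_{p',-s}\gtrsim\delta^{-1/p'}$ for small $\delta$, and the proof is complete.
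\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar} D.~E. Barrett, \emph{Behavior of the Bergman projection on the Diederich--Forn\ae{}ss worm}, Acta Math. \textbf{168} (1992), 1--10.

\bibitem{BS} D.~E. Barrett and S.~\c{S}ahuto\u{g}lu, \emph{Irregularity of the Bergman projection on worm domains in $\C^n$}, Michigan Math. J. \textbf{61} (2012), 187--198; arXiv:1007.5513.

\bibitem{Bell} S.~R. Bell, \emph{Biholomorphic mappings and the $\dbar$-problem}, Ann. of Math. \textbf{114} (1981), 103--113.

\bibitem{Ber} B.~Berndtsson, \emph{Weighted estimates for $\dbar$ in domains in $\C^n$}, Duke Math. J. \textbf{66} (1992), 239--255.

\bibitem{BC} B.~Berndtsson and Ph.~Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. \textbf{235} (2000), 1--10.

\bibitem{BoS} H.~P. Boas and E.~J. Straube, \emph{The Bergman projection on Hartogs domains in $\C^2$}, Trans. Amer. Math. Soc. \textbf{331} (1992), 529--540.

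\bibitem{Chr91} M.~Christ, \emph{On the $\dbar$ equation in weighted $L^2$ norms in $\C^1$}, J. Geom. Anal. \textbf{1} (1991), 193--230.

\bibitem{Chr96} M.~Christ, \emph{Global $C^\infty$ irregularity of the $\dbar$-Neumann problem for worm domains}, J. Amer. Math. Soc. \textbf{9} (1996), 1171--1185.

\bibitem{DF} K.~Diederich and J.~E. Forn\ae{}ss, \emph{Pseudoconvex domains: an example with nontrivial Nebenh\"ulle}, Math. Ann. \textbf{225} (1977), 275--292.

\bibitem{JK} D.~Jerison and C.~E. Kenig, \emph{The inhomogeneous Dirichlet problem in Lipschitz domains}, J. Funct. Anal. \textbf{130} (1995), 161--219.

\bibitem{Ker} N.~Kerzman, \emph{The Bergman kernel function. Differentiability at the boundary}, Math. Ann. \textbf{195} (1972), 149--158.

\bibitem{Kis} C.~O. Kiselman, \emph{A study of the Bergman projection in certain Hartogs domains}, Proc. Sympos. Pure Math. \textbf{52}, Part 3 (1991), 219--231.

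\bibitem{Kohn} J.~J. Kohn, \emph{Global regularity for $\dbar$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. \textbf{181} (1973), 273--292.

\bibitem{KMPS} S.~G. Krantz, A.~Monguzzi, M.~M. Peloso and C.~Stoppato, \emph{Irregularity of the Bergman projection on smooth unbounded worm domains}, Mediterr. J. Math. \textbf{20} (2023), Paper 128.

\bibitem{KP} S.~G. Krantz and M.~M. Peloso, \emph{The Bergman kernel and projection on non-smooth worm domains}, Houston J. Math. \textbf{34} (2008), 873--950.

\bibitem{KPS} S.~G. Krantz, M.~M. Peloso and C.~Stoppato, \emph{Bergman kernel and projection on the unbounded Diederich--Forn\ae{}ss worm domain}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{16} (2016), 1153--1183.

\bibitem{KPS25} S.~G. Krantz, M.~M. Peloso and C.~Stoppato, \emph{On a higher dimensional worm domain and its geometric properties}, J. London Math. Soc. \textbf{111} (2025), e70195.

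\bibitem{Lig} E.~Ligocka, \emph{Estimates in Sobolev norms $\|\cdot\|^s_p$ for harmonic and holomorphic functions and interpolation between Sobolev and H\"older spaces of harmonic functions}, Studia Math. \textbf{86} (1987), 255--271.

\bibitem{Liu} B.~Liu, \emph{The Diederich--Forn\ae{}ss index I: for domains of non-trivial index}, Adv. Math. \textbf{353} (2019), 776--801.

\bibitem{PS} D.~H. Phong and E.~M. Stein, \emph{Estimates for the Bergman and Szeg\H{o} projections on strongly pseudo-convex domains}, Duke Math. J. \textbf{44} (1977), 695--704.

\bibitem{Str} E.~J. Straube, \emph{Lectures on the $L^2$-Sobolev Theory of the $\dbar$-Neumann Problem}, European Mathematical Society, Z\"urich, 2010.

\bibitem{Wang} X.~Wang, \emph{A curvature formula associated to a family of pseudoconvex domains}, Ann. Inst. Fourier \textbf{67} (2017), 269--313.

\bibitem{ZZ} R.~Zhao and K.~Zhu, \emph{Theory of Bergman spaces in the unit ball of $\C^n$}, M\'em. Soc. Math. Fr. \textbf{115} (2008).

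\bibitem{Zhu} K.~Zhu, \emph{Spaces of Holomorphic Functions in the Unit Ball}, Graduate Texts in Mathematics 226, Springer, New York, 2005.

\end{thebibliography}

\end{document}
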